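\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\act}{\mathfrak a}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}

\title{Singular continuous spectrum at a fixed Diophantine frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

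\begin{document}

\begin{abstract}
For analytic one-frequency Schr\"odinger operators with Diophantine frequency, a positive Lyapunov exponent implies Anderson localization for almost every phase. We show that this conclusion is unstable at every supercritical potential and every Diophantine frequency. For each $\alpha<1$, an arbitrarily $C^\alpha$-small perturbation makes the spectrum purely singular continuous for almost every phase, while the Lyapunov exponent stays continuous and uniformly close to the original one. For each $\alpha<2$, a $C^\infty$ perturbation which is arbitrarily small in $C^\alpha$ creates almost sure singular continuous spectrum, and a singular part of the density of states, in any prescribed supercritical energy window. Both results apply to the almost Mathieu operator at every supercritical coupling. The proof makes Rellich functions exactly constant and then splits them repeatedly by resonant tunneling, while random shifts along Rokhlin towers keep the Lyapunov exponent under control.
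\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\T=\R/\Z$. To a continuous function $V:\T\to\R$ one associates the operators
\begin{align*}
 [H_V(x)u](j)=-u(j-1)-u(j+1)+V(x+j\omega)u(j)
\end{align*}
on $\ell^2(\Z)$. Throughout the paper, $\omega$ is an arbitrary fixed Diophantine number:
\begin{align}\label{eq:DC}
 \|k\omega\|_\T\geq c_\omega|k|^{-\tau},\qquad k\in\Z\setminus\{0\},
\end{align}
with $c_\omega>0$ and $\tau>1$. We write $L_V(E)$ for the Lyapunov exponent and $\mu_x$ for the spectral measure of $H_V(x)$ at the origin. Then $\nu_V=\int\mu_x\,dx$ is the density of states (DOS). We put $\nu_V^{\rm sc}=\int\mu_x^{\rm sc}\,dx$. By ergodicity, $\nu_V^{\rm sc}(\cK)>0$ implies that $H_V(x)$ has singular continuous spectrum in $\cK$ for almost every $x$.

\begin{theorem}\label{thm:holder}
Let $V_0$ be Lipschitz, and let $L_{V_0}$ be continuous and positive on $\R$. For every $0<\alpha<1$ and $\delta>0$ there is $V\in C^\alpha(\T)$ such that $L_V$ is continuous,
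\begin{align}\label{eq:close}
 \|V-V_0\|_{C^\alpha}<\delta,\qquad \sup_{E\in\R}|L_V(E)-L_{V_0}(E)|<\delta,
\end{align}
and $H_V(x)$ has purely singular continuous spectrum for almost every $x$.
\end{theorem}

\begin{theorem}\label{thm:smooth}
Let $V_0$ be real analytic. Let $\mathcal J$ be a compact interval on which $L_{V_0}>0$ and whose interior meets the spectrum. For every $0<\alpha<2$ and $\delta>0$ there are $V\in C^\infty(\T)$ and a compact set $\cK\subset\mathcal J$ of Hausdorff dimension zero such that $L_V$ is continuous, \eqref{eq:close} holds, and $\nu_V^{\rm sc}(\cK)>0$.
\end{theorem}

The Lyapunov exponent of an analytic potential is continuous~\cite{BJ}. Hence both theorems apply to $V_0=2\lambda\cos2\pi x$ with any $\lambda>1$, for instance at the golden mean, and they give $L_V>\log\lambda-\delta$ on $\R$. Theorem~\ref{thm:smooth} also shows that for smooth potentials with positive Lyapunov exponent, the integrated density of states (IDS) need not be absolutely continuous, nor H\"older continuous of any order. At large coupling the singular continuous part can carry nearly all of the DOS.

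\begin{theorem}\label{thm:large}
Let $v_0\in C^\infty(\T)$, and let $\mathfrak m$ be the measure of the interior of $\{v_0'=0\}$. Fix an integer $p\geq1$ and $\delta>0$. For every sufficiently large $\lambda$ there are $v\in C^\infty(\T)$ with $\|v-v_0\|_{C^p}<\delta$ and a compact set $\cK$ of Hausdorff dimension zero such that $L_{\lambda v}$ is continuous,
\begin{align*}
 \inf_{E\in\R}L_{\lambda v}(E)\geq(1-\delta)\log\lambda,\qquad \nu^{\rm sc}_{\lambda v}(\cK)\geq\mathfrak m-\delta.
\end{align*}
\end{theorem}

Note that every smooth function with one infinitely flat point is a $C^\infty$ limit of functions with $\mathfrak m>0$. For $\alpha<1$, every smooth function is a $C^\alpha$ limit of smooth functions with $\mathfrak m$ arbitrarily close to $1$.

Localization for quasi-periodic operators was first proved at large coupling. Sinai~\cite{Sinai} and Fr\"ohlich, Spencer, and Wittwer~\cite{FSW} treated cosine-like potentials, and Eliasson~\cite{El} obtained pure point spectrum for Gevrey potentials under a transversality condition. Jitomirskaya~\cite{Jit} proved localization for the almost Mathieu operator throughout the supercritical regime. As recounted in~\cite{GJ}, it was essentially conjectured in \cite[Remark~3]{Jit} that, for rather general potentials, positivity of the Lyapunov exponent should imply localization for every Diophantine frequency and almost every phase. Bourgain and Goldstein~\cite{BG} proved a version for analytic potentials and almost every frequency, and Klein~\cite{Klein} extended it to transversal Gevrey potentials at large coupling.

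The analytic theory at a fixed frequency has recently been completed. Ge and Jitomirskaya~\cite{GJ} proved localization on $\{L>0\}$ for every Diophantine frequency and almost every phase, together with absolute continuity of the IDS there. Cantor spectrum on $\{L>0\}$ was proved by Ge, Jitomirskaya, and You~\cite{GJY} and, by a finite-volume method at Diophantine frequencies, by Han, Schlag, and Yang~\cite{HSY}.

Some of these conclusions need very little regularity. Wang and Xu~\cite{WX} proved the Cantor spectrum theorem for a class containing all $C^1$ potentials. Jitomirskaya, Levi, and Stoiber~\cite{JLS} proved localization on $\{L>0\}$ for potentials that are monotone and $C^1$ on $[0,1)$, even with long flat pieces. Our theorems show that no such extension of~\cite{GJ} to H\"older or to $C^\infty$ potentials on the circle exists. The restriction $\alpha<2$ matches the $C^2$ hypothesis under which cosine-like potentials are known to localize at large coupling, see Forman and VandenBoom~\cite{FV}.

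The classical obstructions to localization are near repetitions of the potential, as in Gordon's argument~\cite{AS}, and near reflections~\cite{JS}. For H\"older potentials and Diophantine frequencies, the first does not apply and the second concerns a null set of phases. Repetitions are also behind the results for generic continuous potentials in~\cite{BD} and the limit-periodic examples in~\cite{Av,DG}. A different failure of the analytic theory is the discontinuity of the Lyapunov exponent~\cite{WY,XZ}, which does not occur in our examples.

Our potentials depend on $\omega$, so we make no claim about localization for almost every frequency. In Theorems~\ref{thm:smooth} and~\ref{thm:large} we do not exclude a point component.

\subsection{Outline of the proof}
\

Following~\cite{HSY}, we call the eigenvalues of a Dirichlet restriction, viewed as functions of the phase, \emph{Rellich functions}. Localization proofs exclude resonances by showing that these functions move. We make some of them constant on short intervals of phases. Two visits of an orbit to such an interval then carry states of the same energy.

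In Section~\ref{sec:pair} we group consecutive visits into pairs and give each pair its own random energy shift. This removes most resonances other than the one between partners. A much smaller correction makes the partners hybridize with weights $3/4$ and $1/4$, and makes both new Rellich functions constant again. The correction exists because the squares of the eigenfunctions are linearly independent, with a bound that survives hybridization. It is governed by the boundary values of the eigenfunctions. It is therefore smaller than any power of the scale on which it varies, and the iteration converges in $C^\infty$.

The Lyapunov exponent is controlled in Section~\ref{sec:tower}, without large deviation estimates. Independent shifts on the columns of a Rokhlin tower spread out the DOS at all energies at once. The Thouless formula then preserves the exponent and gives the decay of the new eigenfunctions.

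It remains to create constant Rellich functions. In $C^\alpha$ with $\alpha<1$, any Rellich function can be flattened on short intervals at little cost. In Section~\ref{sec:holder} we do this infinitely often, and no eigenvalue survives. For $1\leq\alpha<2$ we need a critical point. Section~\ref{sec:smooth} starts from the isolated local maximum with localized eigenfunction that was constructed in~\cite{HSY} in order to open gaps.

Several ingredients have precedents. Delocalization by tunneling on a hierarchy of scales was studied by Jona-Lasinio, Martinelli, and Scoppola~\cite{JMS}. Craig~\cite{Craig} and P\"oschel~\cite{Po} constructed almost periodic potentials by prescribing eigenvalues. Random variations of the sampling function at all scales were used by Chan~\cite{Chan} and Chulaevsky~\cite{Chu} to remove resonances.

\subsection{AI Declaration}
\

The arguments and the text of this paper were produced by an AI system.

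\section{Preliminaries}\label{sec:prelim}

To cover large coupling, we allow a hopping amplitude $0<h\leq1$:
\begin{align*}
 [H_v(x)u](j)=-hu(j-1)-hu(j+1)+v(x+j\omega)u(j).
\end{align*}
Except in the proof of Theorem~\ref{thm:large}, we take $h=1$. All potentials are bounded by a fixed number $M$. Constants $c,C$ do not depend on $h$.

\subsection{Finite volume, DOS, and Lyapunov exponent}
\

For a finite set $\Lambda\subset\Z$ and $w\in\C^\Lambda$, let $J_\Lambda(w)$ be the matrix with diagonal $w$ and with entries $-h$ between neighboring sites. The Dirichlet restriction of $H_v(x)$ is $H_\Lambda(x)=J_\Lambda((v(x+j\omega))_j)$. Vectors on $\Lambda$ are extended by zero, and $e_j$ denotes the standard basis.

We refer to \cite{DF} for the general theory. By the Thouless formula,
\begin{align*}
 L_v(z)=\int\log\frac{|z-E|}{h}\,d\nu_v(E)
\end{align*}
is the Lyapunov exponent of the potential $v/h$ at energy $z/h$. It follows that $L_v(E+it)$ decreases to $L_v(E)$ as $t\downarrow0$. Write $\nu(E\pm t)$ for $\nu([E-t,E+t])$. By the min-max principle, $\|v-v'\|_\infty\leq\sigma$ implies
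\begin{align}\label{eq:minmax}
 \nu_{v'}(E\pm t)\leq\nu_v(E\pm(t+\sigma)),\qquad |L_{v'}(E+it)-L_v(E+it)|\leq\sigma/t.
\end{align}
If $L_v$ is continuous on $\R$, then
\begin{align}\label{eq:dini}
 \sup_E|L_v(E+it)-L_v(E)|\to0,\qquad \sup_E\nu_v(E\pm t)\log(1/t)\to0\qquad(t\downarrow0).
\end{align}
The first limit is Dini's theorem. The second follows from the first, because
\begin{align*}
 L_v(E+i\sqrt t)-L_v(E+it)\geq\tfrac12\,\nu_v(E\pm t)\log\tfrac1{2t}.
\end{align*}

\subsection{Returns, towers, and equidistribution}
\

Let $q_n$ be the continued fraction denominators of $\omega$. By \eqref{eq:DC}, $q_{n+1}\leq Cq_n^\tau$.

\begin{lemma}\label{lem:rot}
\textup{(i)} The time between consecutive visits of an orbit to an interval of length $r$ lies in $[cr^{-1/\tau},Cr^{-\tau}]$.

\textup{(ii)} Let $N$ be large and $0<s\leq N^{-4\tau^3}$. There is a family of half-open intervals $Y$ of length $s$ such that the sets $Y+j\omega$, $0\leq j<N$, are pairwise disjoint and have total measure at least $1-2/N$.
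\end{lemma}

\begin{proof}
The lower bound in (i) is \eqref{eq:DC}. For the upper bound, note that $q_n$ consecutive orbit points are $2/q_n$-dense, and take the first $q_n>4/r$.

For (ii), let $q_{n-1}$ be the first denominator exceeding $N^2$. The circle is the disjoint union of two towers of heights $q_n,q_{n-1}$ over intervals of lengths $\|q_{n-1}\omega\|,\|q_n\omega\|\geq cN^{-2\tau^3}$. Cut the heights into pieces of length $N$ and the bases into pieces of length $s$. Each operation loses measure at most $1/N$.
\end{proof}

\begin{lemma}\label{lem:equi}
For Lipschitz functions $v$ and $G$, every $x$, and every interval $I\subset\Z$,
\begin{align*}
 \Big|\frac1{|I|}\tr G(H_I(x))-\int G\,d\nu_v\Big|\leq C\Lip(G)\,(1+\Lip(v))\,|I|^{-1/(2\tau)}.
\end{align*}
\end{lemma}

\begin{proof}
Normalize $G(0)=0$ and $\Lip(G)=1$. Put $n=\lfloor|I|^{1/2}\rfloor$ and $\varphi(x)=n^{-1}\tr G(H_{[0,n)}(x))$. By min-max, $\Lip(\varphi)\leq\Lip(v)$. Each cut of $I$ is a perturbation of rank two. Cutting $I$ into blocks of length $n$ and averaging over the $n$ positions of the cuts, we find
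\begin{align*}
 \frac1{|I|}\tr G(H_I(x))=\frac1{|I|}\sum_{j\in I}\varphi(x+j\omega)+O(1/n).
\end{align*}
Letting $I$ grow with $n$ fixed shows in the same way that $\int G\,d\nu_v=\int\varphi+O(1/n)$. Finally, apply the Denjoy--Koksma inequality to $\varphi$ with the largest $q_k\leq n$, which satisfies $q_k\geq cn^{1/\tau}$.
\end{proof}

\subsection{Schur complements}\label{sec:schur}
\

Let $\Lambda$ be an interval and let $S\subset\Lambda$ consist of one or two sites. Suppose that $J_{\Lambda\setminus S}(w)-E$ is invertible. For $m\in S$, let $\psi_m=\psi_m(w,E)$ be the vector that equals $e_m$ on $S$ and satisfies $(J_\Lambda(w)-E)\psi_m=0$ off $S$. Put
\begin{align*}
 F_{mn}(w,E)=\big[(J_\Lambda(w)-E)\psi_m\big](n)=\psi_n^t(J_\Lambda(w)-E)\psi_m,\qquad m,n\in S.
\end{align*}
The eigenvectors of $J_\Lambda(w)$ with eigenvalue $E$ are the vectors $\sum c_m\psi_m$ with $Fc=0$. The derivatives of $\psi_m$ vanish on $S$, so
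\begin{align}\label{eq:FH}
 \partial_{w_j}F_{mm}=\psi_m(j)^2,\qquad \partial_EF_{mm}=-\sum_j\psi_m(j)^2.
\end{align}
Let $I$ be the part of $\Lambda$ to the left of $m=\min S$. If $S=\{m<m'\}$, let $I'=(m,m')$. Cramer's rule gives
\begin{align}\label{eq:cramer}
 \psi_m(\min\Lambda)=\frac{h^{|I|}}{\det(J_I(w)-E)},\qquad F_{mm'}=\frac{-h^{|I'|+1}}{\det(J_{I'}(w)-E)},
\end{align}
and there is a symmetric formula at $\max\Lambda$.

Suppose that $\|(J_{\Lambda\setminus S}(w^0)-E^0)^{-1}\|\leq1/\eta$ with $\eta$ small, and let $\psi^0_m=\psi_m(w^0,E^0)$. Then $1\leq\|\psi_m^0\|\leq3/\eta$. For complex $w,E$ with $\|w-w^0\|_\infty<\eta^{10}$ and $|E-E^0|<\eta^{10}$, a Neumann series yields
\begin{align}\label{eq:neumann}
 \|(J_{\Lambda\setminus S}(w)-E)^{-1}\|\leq2/\eta,\qquad \|\psi_m-\psi_m^0\|\leq4\eta^9\|\psi_m^0\|.
\end{align}

\begin{lemma}\label{lem:delete}
Let $w$ be real, and let $\phi$ be a normalized eigenvector of $J_\Lambda(w)$ whose eigenvalue $E$ has distance at least $d$ from the other eigenvalues. If $\phi(m)\neq0$, then $\|(J_{\Lambda\setminus\{m\}}(w)-E)^{-1}\|\leq4/(d\,\phi(m)^2)$.
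\end{lemma}

\begin{proof}
Let $u(m)=0$ and write $(J_\Lambda-E)u=f+be_m$ with $f=(J_{\Lambda\setminus\{m\}}-E)u$. Pairing with $\phi$ gives $|b|\leq\|f\|/|\phi(m)|$. Hence the component $u^\perp$ of $u$ orthogonal to $\phi$ has norm at most $2\|f\|/(d|\phi(m)|)$. Since $u(m)=0$, we have $u=u^\perp-u^\perp(m)\phi/\phi(m)$, and the claim follows.
\end{proof}

\section{Perturbations along a tower}\label{sec:tower}

Fix $c_*>0$ and $A\geq100\tau^3$. From now on, $\rho$ is smaller than a threshold depending only on $\omega,M,c_*,A$.

\subsection{Stages and flat towers}
\

\begin{definition}
A \emph{stage} consists of a potential $v$ and numbers $\rho,g,P,\gamma$, with derived parameters
\begin{align*}
 r=\rho^A,\qquad a=(rg)^P,\qquad \eta=a^4,\qquad \varepsilon=(rg)^{P^3},
\end{align*}
such that $0<g\leq1$, $P\geq A^3$, and
\begin{align}
 &\Lip(v),\ P,\ \log(1/g),\ \log(1/h)\ \leq\ 1/\rho,\label{eq:A1}\\
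 &\nu_v(E\pm\rho)\log(1/\eta)\leq\gamma\quad\text{for all }E\in\R.\label{eq:A2}
\end{align}
An energy $E\in\R$ is \emph{good} if $L_v(E+i\rho^2)\geq2c_*+\gamma$.
\end{definition}

\begin{definition}
A \emph{flat tower} for a stage, of height $\ell\leq1/\rho$ and with constant $\kappa\geq\rho$, is a finite family of intervals $X$ of length $r$, called \emph{cells}. The sets $X+j\omega$, $j\in\Lambda=[0,\ell)$, are required to be pairwise disjoint. Each cell carries a set $\act_X\subset\Lambda$ of \emph{active sites} and \emph{active energies} $E_{X,m}$, $m\in\act_X$, such that the following hold for all $x\in X$.
\begin{enumerate}
\item[(T1)] $E_{X,m}$ is an eigenvalue of $H_\Lambda(x)$, and $\|(H_{\Lambda\setminus\{m\}}(x)-E_{X,m})^{-1}\|\leq1/g$.
\item[(T2)] Its real normalized eigenvector $\phi_m$ satisfies $\|(H_v(x)-E_{X,m})\phi_m\|\leq\varepsilon$.
\item[(T3)] $\|\sum_mc_m\phi_m^2\|_{\ell^1}\geq\kappa\sum_m|c_m|$ for all real $c_m$.
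\end{enumerate}
We call the vectors $\phi_m$ and their translates \emph{states}. The \emph{active set} is $\cA=\bigcup_X\bigcup_{m\in\act_X}(X+m\omega)$.
\end{definition}

By (T3), the active energies of a cell are distinct. By (T1) and Cauchy interlacing, they are at least $g$ apart.

Every step of our construction produces a new stage with parameters
\begin{align}\label{eq:next}
 \rho_+=\eta,\qquad g_+=\exp(-r^{-2\tau}),\qquad P_+=P+1,\qquad \gamma_+=\rho,
\end{align}
and a flat tower of height $N=\lceil r^{-A}\rceil$. In particular $r_+=\eta^A$. The following inequalities are immediate from the definitions:
\begin{equation}\label{eq:sizes}
\begin{gathered}
 \log(1/\eta)\leq\rho^{-3},\qquad \log(1/\varepsilon)\leq\rho^{-5},\qquad \log(1/\eta_+)\leq\log(1/\varepsilon_+)\leq r^{-3\tau},\\
 N^{10}a\leq g^2,\qquad \varepsilon\leq\eta\,r_+^P,\qquad g_+\leq\eta/2,\qquad 2e^{-c_*\sqrt N}\leq\varepsilon_+ .
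\end{gathered}
\end{equation}

\subsection{Random shifts}\label{sec:shifts}
\

From here to the end of Section~\ref{sec:holder}, let $\Lambda=[0,N)$. Its \emph{bulk} consists of the sites with at least $\sqrt N$ sites of $\Lambda$ on either side. Take the intervals $Y$ of Lemma~\ref{lem:rot} with $s=N^{-A}$, and obtain $Y^\circ$ by removing length $s/N$ at both ends. Pack $Y^\circ$ with disjoint intervals $Z$ of length $r_+(1+2/N)$. Let $Z^\circ$ be the middle part of $Z$ of length $r_+$, and let $z$ be its midpoint. The intervals $Z^\circ$ will be the new cells. The sets $Z^\circ+j\omega$, $j\in\Lambda$, cover all but measure $C/N$.

Choose smooth cutoffs $0\leq\chi_Y,\chi_Z\leq1$, supported in the interiors of $Y,Z$ and equal to $1$ on $Y^\circ,Z^\circ$. Their $i$-th derivatives may be taken to be at most $C_i(N/s)^i$ and $C_i(N/r_+)^i$. We change the potential twice, and only on the tower:
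\begin{align*}
 \tilde v(y+j\omega)&=v(y+j\omega)+\chi_Y(y)(t_Y+t_{Y,j}),&&y\in Y,\ j\in\Lambda,\\
 v_+(y+j\omega)&=\tilde v(y+j\omega)+\chi_Z(y)u_{Z,j}(y),&&y\in Z,\ j\in\Lambda.
\end{align*}
The $t_{Y,j}\in[0,a]$ are random variables to be specified. The $t_Y$ are uniform on $[0,a]$ and independent of each other and of all $t_{Y,j}$. The functions $u_Z:Z\to\R^\Lambda$ will satisfy, in the supremum norm on $\R^\Lambda$,
\begin{align}\label{eq:ubound}
 \|u_Z\|_\infty\leq r_+\eta^{-1/2},\qquad \Lip(u_Z)\leq\eta^{-1/2}.
\end{align}
Since $aN/s\leq r$, it follows that
\begin{align}\label{eq:change}
 \|v_+-v\|_\infty\leq3a,\qquad \Lip(\tilde v-v)\leq Cr,\qquad \Lip(v_+-\tilde v)\leq CN\eta^{-1/2}.
\end{align}
We write $w(y)=(\tilde v(y+j\omega))_{j\in\Lambda}$.

\begin{lemma}\label{lem:spread}
With probability at least $3/4$, the following holds for all $u_Z$ satisfying \eqref{eq:ubound}. The potential $v_+$ and the parameters \eqref{eq:next} form a stage, and
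\begin{align}\label{eq:Lchange}
 |L_{v_+}(E+i\rho_+^2)-L_v(E+i\rho^2)|\leq2\gamma+\rho,\qquad E\in\R.
\end{align}
\end{lemma}

\begin{proof}
The bounds \eqref{eq:A1} follow from \eqref{eq:change} and \eqref{eq:next}. To prove \eqref{eq:A2}, let $\sigma(y)=\spec J_\Lambda(w(y))$. Let $m_N$ be the measure $N\,dy$ on $\bigcup Y^\circ$, whose mass is at most one. Consider
\begin{align*}
 W=(m_N\otimes m_N)\{(y,y'):\dist(\sigma(y),\sigma(y'))\leq4\eta\}.
\end{align*}
Pairs in the same $Y$ contribute at most $Ns$. If $y\in Y^\circ$ and $y'\notin Y$, then $t_Y$ translates $\sigma(y)$ and does not affect $\sigma(y')$. Hence $\mathbb EW\leq Ns+8N^2\eta/a\leq N^{-3}$, and $W\leq N^{-2}$ with probability at least $3/4$. In that case, for every $E$ at once,
\begin{align*}
 m_N\{y:\dist(E,\sigma(y))\leq2\eta\}\leq\sqrt W\leq1/N.
\end{align*}
Now decompose a long orbit segment into the blocks that start in $\bigcup Y^\circ$ and the remaining sites. Deleting a site or cutting a bond changes the number of eigenvalues in an interval by at most two. Therefore $\nu_{\tilde v}(E\pm2\eta)\leq C/N$. By \eqref{eq:minmax} and \eqref{eq:sizes},
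\begin{align*}
 \nu_{v_+}(E\pm\rho_+)\log(1/\eta_+)\leq CN^{-1}r^{-3\tau}\leq\gamma_+ .
\end{align*}

For \eqref{eq:Lchange}, split the Thouless integral at distance $\rho/2$ from $E$:
\begin{align*}
 0\leq L_{v_+}(E+i\rho^2)-L_{v_+}(E+i\eta^2)\leq2\nu_{v_+}(E\pm\rho/2)\log(1/\eta)+2\rho^2\leq2\gamma+2\rho^2.
\end{align*}
By \eqref{eq:minmax}, replacing $v_+$ by $v$ in the first term costs at most $3a/\rho^2$.
\end{proof}

Suppose that we perform infinitely many such steps, and denote the stages by $(v_k,\rho_k,\dots)$, $k\geq0$. Then $v_k$ converges uniformly to a potential $V$. By \eqref{eq:Lchange}, the functions $L_{v_k}(\cdot+i\rho_k^2)$ converge uniformly, and by \eqref{eq:minmax} their limit is $L_V$. Thus $L_V$ is continuous, and
\begin{equation}\label{eq:limit}
\begin{gathered}
 \|V-v_k\|_\infty\leq4a_k,\\
 |L_{v_k}(E+i\rho_k^2)-L_{v_0}(E+i\rho_0^2)|,\ \ |L_V(E)-L_{v_0}(E+i\rho_0^2)|\ \leq\ 2\gamma_0+4\rho_0.
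\end{gathered}
\end{equation}
If we start with $\|v_0\|_\infty\leq M-1$, all potentials remain bounded by $M$.

\subsection{A lower bound for determinants}
\

The next lemma holds for every phase. Together with \eqref{eq:cramer}, it is our only source of exponential decay.

\begin{lemma}\label{lem:det}
Let $I$ be an interval with $|I|\geq\rho^{-12\tau}$. Let $w\in\R^I$ satisfy $|w_j-v(x+j\omega)|\leq3a$ for some $x$. Suppose that $E\in\R$ is within $3a$ of a good energy and that $\dist(E,\spec J_I(w))\geq\eta/2$. Then
\begin{align*}
 |\det(J_I(w)-E)|\geq h^{|I|}e^{c_*|I|}.
\end{align*}
\end{lemma}

\begin{proof}
Let $E_j$ be the eigenvalues of $J_I(w)$. They are within $3a$ of those of $H_I(x)$. Apply Lemma~\ref{lem:equi} to $\log|\cdot-E-i\rho^2|$ and to a trapezoidal function supported in $[E-\rho,E+\rho]$. This gives
\begin{align*}
 \frac1{|I|}\sum_j\log\frac{|E_j-E-i\rho^2|}h&\geq2c_*+\gamma-C\rho,\\
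 \frac1{|I|}\#\{j:|E_j-E|\leq\rho/4\}&\leq\nu_v(E\pm\rho)+C\rho^4.
\end{align*}
Removing $i\rho^2$ lowers a term of the sum by at most $8\rho^2$ if $|E_j-E|>\rho/4$, and by at most $\log(1/\eta)$ otherwise. By \eqref{eq:A2} and \eqref{eq:sizes}, the average is lowered by at most $\gamma+C\rho$.
\end{proof}

\subsection{Prescribing eigenvalues}
\

Fix $Z$, and let $w^0=w(z)$ and $\mathcal D(t)=\{w\in\C^\Lambda:\|w-w^0\|_\infty<t\}$. For $y\in Z$ we have $\|w(y)-w^0\|_\infty\leq2r_+/\rho<\eta^{13}$. In the following lemma, all spaces carry supremum norms.

\begin{lemma}\label{lem:tune}
Let $\phi_m$, $m\in\act$, be at most $N$ real unit vectors on $\Lambda$ satisfying \textup{(T3)} with $\kappa\geq\rho$. Let $T$ be the matrix with rows $\phi_m^2$. Let $\Phi:\mathcal D(\eta^{10})\to\C^{\act}$ be holomorphic and real on real vectors, with
\begin{align*}
 \|\Phi(w^0)\|\leq r_+,\qquad \|D\Phi-T\|\leq\eta^8\quad\text{on }\mathcal D(\eta^{10}/2).
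\end{align*}
Then there is a holomorphic map $U:\mathcal D(\eta^{12})\to\C^\Lambda$, real on real vectors, such that
\begin{align*}
 \Phi(w+U(w))=0,\qquad \|U(w)\|\leq\eta^{-1/4}\|\Phi(w)\|\leq\eta^{11}.
\end{align*}
The function $u_Z(y)=U(w(y))$ satisfies \eqref{eq:ubound}.
\end{lemma}

\begin{proof}
By (T3) and duality, every basis vector of $\R^{\act}$ has a preimage under $T$ of norm at most $1/\rho$. Hence $T$ has a real right inverse $R$ with $\|R\|\leq N/\rho\leq\eta^{-1/5}$. Since $\|D\Phi\|\leq2$, we have $\|\Phi\|\leq3\eta^{12}$ on $\mathcal D(\eta^{12})$. For $w$ in this set, $q\mapsto q-\Phi(w+Rq)$ is a $\frac12$-contraction of the ball of radius $6\eta^{12}$. Its fixed point $q(w)$ is holomorphic, with $\|q(w)\|\leq2\|\Phi(w)\|$ and $\|Dq\|\leq4$. Put $U=Rq$. Then \eqref{eq:ubound} follows from $\|\Phi(w(y))\|\leq5r_+/\rho$ and $\Lip(w)\leq2/\rho$.
\end{proof}

\section{Resonant pairs of flat Rellich functions}\label{sec:pair}

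The following proposition is the main step of the construction.

\begin{proposition}\label{prop:pair}
Suppose that a stage has a flat tower with constant $\kappa$ and that all its active energies are good. Then the perturbations of Section~\ref{sec:shifts} can be chosen so that the conclusions of Lemma~\ref{lem:spread} hold and the new stage has a flat tower with constant $\kappa/3$ and the following properties.
\begin{enumerate}
\item $\cA_+\subset\cA$ and $\mes(\cA\setminus\cA_+)\leq r^2$.
\item The new active sites come in pairs $m,m'$. The corresponding energies $E_+,E_-$ are within $3a$ of an old active energy, and $g_+\leq E_+-E_-\leq\varepsilon$. Up to errors of norm at most $\eta$, the two new states are
\begin{align}\label{eq:mix}
 \pm\tfrac{\sqrt3}2\phi_m\pm\tfrac12\phi_{m'},\qquad \pm\tfrac12\phi_m\pm\tfrac{\sqrt3}2\phi_{m'}.
\end{align}
Here $\phi_m,\phi_{m'}$ are old states with disjoint supports and active sites $m,m'$.
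\item $u_Z=U\circ w$ with $U$ as in Lemma~\ref{lem:tune}, and $\|v_+-\tilde v\|_\infty\leq r_+^P$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: pairing the boxes.}
Call $Y$ clean if no $Y+j\omega$, $j\in\Lambda$, contains an endpoint of an old cell. There are at most $1/r$ old cells, so the columns over the other intervals $Y$ have measure at most $2Ns/r$. In those columns we put $t_{Y,j}=0$.

For clean $Y$, a \emph{box of type} $X$ is an interval $B=[j,j+\ell)$ in the bulk with $Y+j\omega\subset X$. Distinct boxes are disjoint. For each type, pair the first box with the second, the third with the fourth, and so on. By Lemma~\ref{lem:rot}, partners $B,B'$ are translates of each other by an integer in $[cr^{-1/\tau},Cr^{-\tau}]$. In particular they are not adjacent. At most one box of each type is left over, and these boxes contain at most $1/r$ sites in total.

Give each pair an independent variable $t$, uniform on $[0,a]$, and put $t_{Y,j}=t$ for $j\in B\cup B'$. On all other sites put $t_{Y,j}=0$.

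Let $m\in B$ and $m'\in B'$, with $m<m'$, correspond to the same active site of $X$. Denote its energy by $E_X$, and put $\bar E=E_X+t_Y+t$. For $y\in Y^\circ$, the potential has changed by a constant on $B\cup B'$. Hence the old states $\phi_m,\phi_{m'}$ at phase $y$, supported in $B$ and $B'$, satisfy
\begin{align}\label{eq:quasi}
 \|(J_\Lambda(w(y))-\bar E)\phi_m\|\leq\varepsilon,\qquad \|(J_\Lambda(w(y))-\bar E)\phi_{m'}\|\leq\varepsilon.
\end{align}

\emph{Step 2: removing other resonances.}
Let $S=\{m,m'\}$. We keep the pair $S$ as active sites of a cell $Z^\circ\subset Y^\circ$ if
\begin{align}\label{eq:keep}
 \|(J_{\Lambda\setminus S}(w^0)-\bar E)^{-1}\|\leq1/\eta,\qquad w^0=w(z).
\end{align}
Condition on all variables except $t$, and split $\Lambda\setminus S$ into $(B\cup B')\setminus S$ and the rest. The first diagonal block of $J_{\Lambda\setminus S}(w^0)-\bar E$ does not depend on $t$. By (T1), its inverse has norm at most $1/g$. The Schur complement on the rest therefore has the form $Q-t$, where $Q$ is real symmetric and independent of $t$. Thus the left side of \eqref{eq:keep} is at most
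\begin{align*}
 g^{-1}+9g^{-2}/\dist(t,\spec Q),
\end{align*}
and \eqref{eq:keep} fails with probability at most $36N\eta/(ag^2)\leq N^{-2}$.

With probability at least $3/4$, the active phases lost in this way have measure at most $4N^{-2}$. Fix a realization for which this and Lemma~\ref{lem:spread} both hold. The other losses are the part of $\T$ outside the new tower, the columns that are not clean, the boxes not contained in the bulk, and the leftover boxes. Their total measure is at most $CN^{-1/2}$. This proves (1).

\emph{Step 3: the tunneling amplitude.}
Fix $Z$ and a kept pair $S$. We use the notation of Section~\ref{sec:schur} with $E^0=\bar E$. Put $n_m=\|\psi_m^0\|^2$, define $n_{m'}$ likewise, and define $\Theta>0$ and $E_\pm$ by
\begin{align*}
 F_{mm'}(w^0,\bar E)^2=\tfrac3{16}\,\Theta^2n_mn_{m'},\qquad E_\pm=\bar E\pm\Theta/2.
\end{align*}
By \eqref{eq:cramer}, Lemma~\ref{lem:det}, and the trivial upper bound on determinants,
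\begin{align*}
 (h/C)^{Cr^{-\tau}}\leq|F_{mm'}(w^0,\bar E)|\leq\exp(-c_*\rho^{-12}).
\end{align*}
Since $1\leq n_m,n_{m'}\leq9/\eta^2$, it follows from \eqref{eq:A1} and \eqref{eq:sizes} that
\begin{align}\label{eq:Theta}
 4g_+\leq\Theta\leq\varepsilon.
\end{align}
For $w\in\mathcal D(\eta^{10})$, formula \eqref{eq:cramer} also gives
\begin{align}\label{eq:ratio}
 F_{mm'}(w,E_\pm)/F_{mm'}(w^0,\bar E)=1+O(N\eta^9).
\end{align}
Indeed, the ratio is $1/\det(1+K)$ for a matrix $K$ of size at most $N$ and norm at most $2\eta^9$. So the amplitude is nearly constant on a polydisk that is much larger than the amplitude itself.

Next we compare $\psi_m$ with the old state. At $(w(y),\bar E)$ with $y\in Z$, the vector $\phi_m-\phi_m(m)\psi_m$ vanishes on $S$. By \eqref{eq:quasi} and \eqref{eq:neumann}, its norm is at most $2\varepsilon/\eta$. Moreover, $F_{mm}\phi_m(m)=\psi_m^t(J_\Lambda-\bar E)\phi_m$. Hence, at $(w(y),\bar E)$,
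\begin{align}\label{eq:old}
 \psi_m/\|\psi_m\|=\pm\phi_m+O(\varepsilon/\eta),\qquad |F_{mm}|\leq2\varepsilon\|\psi_m\|^2.
\end{align}
The same holds for $m'$. In the rest of the proof, $\phi_m$ and $\phi_{m'}$ are taken at $y=z$.

\emph{Step 4: the equations.}
We want both $E_+$ and $E_-$ to be eigenvalues. For $w\in\mathcal D(\eta^{10})$ let
\begin{align*}
 \hat n_m(w)=\frac{F_{mm}(w,E_-)-F_{mm}(w,E_+)}\Theta,\qquad b_\pm(w)=\frac{F_{mm'}(w,E_\pm)^2}{\Theta^2\hat n_m\hat n_{m'}},
\end{align*}
where $\hat n_{m'}$ is defined in the same way as $\hat n_m$. By \eqref{eq:FH}, \eqref{eq:neumann}, and \eqref{eq:ratio}, we have $\hat n_m=n_m(1+O(\eta^9))$ and $b_\pm=\frac3{16}+O(\eta^8)$. Consider the system
\begin{align}\label{eq:xizeta}
 \xi(\zeta-1)=b_+,\qquad(\xi+1)\zeta=b_-.
\end{align}
For $b_\pm=\frac3{16}$ it has the solution $(-\frac14,\frac14)$, with Jacobian determinant $-\frac12$. It therefore has a holomorphic solution $(\xi(w),\zeta(w))=(-\frac14,\frac14)+O(\eta^8)$, which is real for real $w$. Define
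\begin{align*}
 \Phi_m(w)=\frac{F_{mm}(w,E_+)-\Theta\hat n_m\xi}{n_m},\qquad \Phi_{m'}(w)=\frac{F_{m'm'}(w,E_-)-\Theta\hat n_{m'}\zeta}{n_{m'}}.
\end{align*}
If both vanish, then
\begin{align}\label{eq:entries}
 (F_{mm},F_{m'm'})=\begin{cases}\Theta\,\big(\hat n_m\xi,\ \hat n_{m'}(\zeta-1)\big)&\text{at }E_+,\\ \Theta\,\big(\hat n_m(\xi+1),\ \hat n_{m'}\zeta\big)&\text{at }E_-.\end{cases}
\end{align}
By \eqref{eq:xizeta}, $\det F$ then vanishes at both energies.

Collect the functions $\Phi_m,\Phi_{m'}$ of all kept pairs into one map $\Phi$. By \eqref{eq:FH}, \eqref{eq:neumann}, \eqref{eq:old}, and the Cauchy estimate for the term containing $\Theta$,
\begin{align*}
 \|\nabla\Phi_m-\phi_m^2\|_{\ell^1}\leq C(\eta^9+\varepsilon/\eta+\Theta\eta^{-10})\leq\eta^8\quad\text{on }\mathcal D(\eta^{10}/2),
\end{align*}
and likewise for $m'$. By \eqref{eq:old} and \eqref{eq:Theta}, $\|\Phi(w(y))\|\leq C\varepsilon$ for $y\in Z$. Since the boxes are disjoint, the old states in $\Lambda$ jointly satisfy (T3) with constant $\kappa$. So Lemma~\ref{lem:tune} applies. It defines $u_Z$ with $\|u_Z\|_\infty\leq\varepsilon/\eta\leq r_+^P$, which proves (3).

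\emph{Step 5: the new tower.}
Let $y\in Z^\circ$. The potential of $H_{v_+}(y)$ on $\Lambda$ is $w=w(y)+u_Z(y)$, and $\Phi(w)=0$. Assign the energy $E_+$ to $m$ and $E_-$ to $m'$. The Schur complement formula reads
\begin{align*}
 (J_{\Lambda\setminus\{m\}}-E_+)^{-1}=(J_{\Lambda\setminus S}-E_+)^{-1}+\psi_{m'}\psi_{m'}^t/F_{m'm'}.
\end{align*}
By \eqref{eq:entries} and \eqref{eq:Theta}, the right side has norm at most $2/\eta+2/\Theta\leq1/g_+$. The same argument applies to $m'$ and $E_-$. This is (T1).

A normalized eigenvector $\phi$ with eigenvalue $E_\pm$ equals $\phi(m)\psi_m+\phi(m')\psi_{m'}$. The sites $m,m'$ lie in the bulk. By \eqref{eq:cramer} and Lemma~\ref{lem:det}, both boundary values of $\phi$ are at most $e^{-c_*\sqrt N}$. By \eqref{eq:sizes}, this gives (T2).

The eigenvector at $E_+$ is proportional to $\psi_m+\theta\psi_{m'}$ with $\theta=-F_{mm}/F_{mm'}$. By \eqref{eq:entries},
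\begin{align*}
 \theta^2\,\hat n_{m'}/\hat n_m=\xi^2/b_+=\tfrac13+O(\eta^8).
\end{align*}
At $E_-$ the roles of $m$ and $m'$ are exchanged, and the ratio is $\zeta^2/b_-=\frac13+O(\eta^8)$. Together with \eqref{eq:neumann} and \eqref{eq:old}, this proves \eqref{eq:mix} with error $O(\eta^8)$. The remaining assertions of (2) follow from \eqref{eq:Theta}.

Finally, up to $O(\eta^8)$ in $\ell^1$, the squares of the new states are $\frac34\phi_m^2+\frac14\phi_{m'}^2$ and $\frac14\phi_m^2+\frac34\phi_{m'}^2$. The inverse of $\frac14\left(\begin{smallmatrix}3&1\\1&3\end{smallmatrix}\right)$ has norm $2$ on $\ell^1$. Hence (T3) holds with constant $\kappa/2-O(\eta^8)\geq\kappa/3$.
\end{proof}

\section{Flattening and the absence of eigenvalues}\label{sec:holder}

\subsection{Creating a flat tower}
\

We use Minami's estimate~\cite{Minami}, in the form with an arbitrary background~\cite{CGK}. Add independent variables, uniform on $[0,a]$, to the diagonal of a fixed real symmetric $N\times N$ matrix. Then the probability that an interval $I$ contains at least two eigenvalues is at most $C(N|I|/a)^2$.

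For a continuous potential $V$ and $\beta>0$, let $\Omega_\beta(V)$ be the set of phases $x$ for which $\mu_x$ has an atom of mass at least $2\beta$. This set is closed. For $x\in\Omega_\beta(V)$, the operator $H_V(x)$ has a normalized eigenfunction $\Psi$ with $|\Psi(0)|^2\geq2\beta$.

\begin{proposition}\label{prop:flat}
Suppose that all energies are good for a stage, and let $2\rho\leq\beta\leq1$. Then the perturbations of Section~\ref{sec:shifts} can be chosen so that the conclusions of Lemma~\ref{lem:spread} hold and the new stage has a flat tower with constant $\beta/3$ and the following properties. Each state satisfies $\phi_m(m)^2\geq\beta/2$. For every continuous $V$ with $\|V-v_+\|_\infty\leq\eta^2$,
\begin{align}\label{eq:capture}
 \mes\cA_+\geq\frac{\beta^3}8\big(\mes\Omega_\beta(V)-r\big).
\end{align}
\end{proposition}

\begin{proof}
Let all $t_{Y,j}$ be independent and uniform on $[0,a]$. Call $Z$ separated if the eigenvalues of $J_\Lambda(w^0)$, $w^0=w(z)$, are at least $a^3$ apart. Cover the spectrum by $C/a^3$ overlapping intervals of length $2a^3$. By Minami's estimate, $Z$ fails to be separated with probability at most $CN^2a\leq N^{-2}$. Fix a realization for which Lemma~\ref{lem:spread} holds and the columns over non-separated $Z$ have measure at most $4N^{-2}$. Those cells get no active sites.

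Let $Z$ be separated, and let $(E_i,\varphi_i)$ be the normalized eigenpairs of $J_\Lambda(w^0)$. Suppose that $\varphi_i(n)^2\geq N^{-3}$ at a bulk site $n$. By Lemma~\ref{lem:delete},
\begin{align}\label{eq:site}
 \|(J_{\Lambda\setminus\{n\}}(w^0)-E_i)^{-1}\|\leq4N^3/a^3\leq1/\eta.
\end{align}
By \eqref{eq:cramer} and Lemma~\ref{lem:det}, the boundary values of such a $\varphi_i$ are at most $e^{-c_*\sqrt N}$.

\emph{Selection.}
Call $i$ peaked if $\varphi_i(m_i)^2\geq\beta$ for some bulk site $m_i$, and fix one such site. Let $n_Z$ be the number of peaked indices. A given site equals $m_i$ for at most $1/\beta$ indices $i$. Select each peaked index independently with probability $\beta^2/4$. For a selected $i$, the sum $\sum\varphi_i(m_{i'})^2$ over the other selected $i'$ has expectation at most $\beta/4$. It therefore exceeds $\beta/2$ with probability at most $1/2$. Deleting the indices for which it does, we find a set of at least $\beta^2n_Z/8$ indices on which
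\begin{align*}
 \sum_{i'\neq i}\varphi_i(m_{i'})^2\leq\beta/2.
\end{align*}
Their sites $m_i$ are distinct, and we declare them active, with energies $E_i$. Summing only over the sites $m_i$ shows that these $\varphi_i$ satisfy (T3) with constant $\beta/2$.

\emph{Flattening.}
For each active $m=m_i$, use Section~\ref{sec:schur} with $S=\{m\}$, and put $\Phi_m(w)=F_{mm}(w,E_i)/\|\psi_m^0\|^2$. Then $\Phi(w^0)=0$. By \eqref{eq:site}, \eqref{eq:FH}, and \eqref{eq:neumann}, we have $\|\nabla\Phi_m-\varphi_i^2\|_{\ell^1}\leq C\eta^9$. Let $u_Z$ be given by Lemma~\ref{lem:tune}.

For $y\in Z^\circ$, the number $E_i$ is then an eigenvalue of the restriction of $H_{v_+}(y)$ to $\Lambda$, with normalized eigenvector $\pm\varphi_i+O(\eta^9)$. Property (T1) follows from \eqref{eq:neumann} and $2/\eta\leq1/g_+$. Property (T2) follows from \eqref{eq:cramer} and Lemma~\ref{lem:det}. Property (T3) holds with constant $\beta/3$, and $\phi_m(m)^2\geq\beta/2$.

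\emph{The measure.}
Let $Z$ be separated, let $y\in Z^\circ$, and let $n$ be a bulk site with $y+n\omega\in\Omega_\beta(V)$. Then $H_V(y)\Psi=E\Psi$ for some normalized $\Psi$ with $|\Psi(n)|^2\geq2\beta$. In the expansion
\begin{align*}
 \Psi(n)=\sum_i\varphi_i(n)\langle\varphi_i,\Psi\rangle,
\end{align*}
the terms with $\varphi_i(n)^2<N^{-3}$ contribute at most $N^{-1/2}$. All other terms have $\|(H_V(y)-E_i)\varphi_i\|\leq3\eta^2$. Since the $E_i$ are $a^3$-separated, all but one of these terms have $|\langle\varphi_i,\Psi\rangle|\leq6\eta^2/a^3\leq\eta$. Thus
\begin{align*}
 \sqrt{2\beta}\leq\max_i|\varphi_i(n)|+N^{-1/2}+N\eta,
\end{align*}
and so $\varphi_i(n)^2\geq\beta$ for some $i$.

One eigenvector accounts for at most $1/\beta$ sites. Hence $n_Z$ is at least $\beta$ times the number of bulk sites $n$ with $y+n\omega\in\Omega_\beta(V)$. The bulk sites of the separated columns cover all but measure $CN^{-1/2}\leq r$. Integrating in $y$ gives \eqref{eq:capture}.
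\end{proof}

\subsection{Purely singular continuous spectrum}
\

\begin{proof}[Proof of Theorem~\ref{thm:holder}]
Take $A$ so large that also $A(1-\alpha)\geq2$, and let $4c_*=\inf L_{V_0}>0$. Start with $v_0=V_0$, $g_0=1$, $P_0=A^3$, and a small $\rho_0$. By \eqref{eq:dini}, condition \eqref{eq:A2} holds with $\gamma_0\to0$ as $\rho_0\to0$.

We apply Proposition~\ref{prop:flat} at each even stage $k$, and Proposition~\ref{prop:pair} at each odd stage. The parameters $\beta_k\geq2\rho_k$ are chosen so that each value $1/n$, $n\geq1$, occurs infinitely often. By \eqref{eq:limit}, all energies are good at all stages, so the process never stops.

By \eqref{eq:ubound}, \eqref{eq:change}, and interpolation,
\begin{align*}
 \|v_{k+1}-v_k\|_{C^\alpha}\leq Cr_k+Cr_{k+1}^{1-\alpha}/\eta_k\leq\rho_k.
\end{align*}
Hence the limit $V$ belongs to $C^\alpha$ and $L_V$ is continuous. For small $\rho_0$, \eqref{eq:limit} and \eqref{eq:dini} give \eqref{eq:close} and $L_V\geq c_*$. By the Ishii--Pastur theorem, $H_V(x)$ has no absolutely continuous spectrum for almost every $x$.

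It remains to exclude eigenvalues. Fix $\beta=1/n$, and let $k$ tend to infinity through the even indices with $\beta_k=\beta$. By \eqref{eq:capture} and Proposition~\ref{prop:pair}(1),
\begin{align}\label{eq:lower}
 \liminf\mes\cA_{k+2}\geq\frac{\beta^3}8\mes\Omega_\beta(V).
\end{align}
Let $x\in\cA_{k+2}$. By \eqref{eq:mix}, there are two states $\phi_\pm$ of stage $k+2$ with $\phi_\pm(0)^2\geq\beta/10$. Their energies satisfy $g_{k+2}\leq E_+-E_-\leq\varepsilon_{k+1}$. By (T2) and \eqref{eq:limit},
\begin{align*}
 \|(H_V(x)-E_\pm)\phi_\pm\|\leq5a_{k+2}=o(g_{k+2}).
\end{align*}
By the spectral theorem, for large $k$ the measure $\mu_x$ gives mass at least $\beta/20$ to each of the two disjoint intervals of radius $g_{k+2}/3$ about $E_+$ and $E_-$. Therefore
\begin{align*}
 \Big(\frac\beta{20}\Big)^2\mes\cA_{k+2}\leq\int_\T(\mu_x\otimes\mu_x)\{(E,E'):0<|E-E'|\leq2\varepsilon_{k+1}\}\,dx.
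\end{align*}
The right side tends to zero by dominated convergence. Comparing with \eqref{eq:lower}, we obtain $\mes\Omega_\beta(V)=0$.

Since $n$ was arbitrary, $\mu_x$ has no atoms for almost every $x$. The same then holds at every site, by covariance. Hence $H_V(x)$ has no eigenvalues for almost every $x$.
\end{proof}

\section{Smooth potentials and DOS mass on a set of dimension zero}\label{sec:smooth}

In the smooth category we cannot afford Proposition~\ref{prop:flat}. We create a single flat tower and then iterate Proposition~\ref{prop:pair}.

\subsection{The iteration}
\

\begin{proposition}\label{prop:iter}
Let $p\geq1$. Consider a stage with $v_0\in C^\infty$, $\|v_0\|_\infty\leq M-1$, $P_0\geq10A^2p$, and $2+\|v_0\|_{C^{2p}}\leq r_0^{-8p}$, where $\rho_0$ is also small in terms of $p$. Suppose that it has a flat tower with constant $1$, and that $L_{v_0}(E+i\rho_0^2)\geq3c_*+2\gamma_0$ at all active energies.

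Then there is $V\in C^\infty$ with $\|V-v_0\|_{C^p}\leq\rho_0$ such that $L_V$ is continuous and \eqref{eq:limit} holds. Moreover, there is a compact set $\cK$ of Hausdorff dimension zero, within distance $\rho_0$ of the active energies, with
\begin{align*}
 \nu^{\rm sc}_V(\cK)\geq\mes\cA_0-2r_0^2.
\end{align*}
\end{proposition}

\begin{proof}
We apply Proposition~\ref{prop:pair} repeatedly. The tower at stage $k$ has constant $3^{-k}\geq\rho_k$. Its active energies remain good, by \eqref{eq:Lchange} and because the function $L_{v_k}(\cdot+i\rho_k^2)$ changes by at most $\rho_k$ when the energy moves by $3a_k$. Thus the process never stops, and $\mes\cA_k\geq\mes\cA_0-2r_0^2$ for all $k$.

\emph{Smoothness.}
Fix $j\geq1$. The bounds on the cutoffs, the Cauchy estimates for $U$, and the chain rule give
\begin{align}\label{eq:Cj}
 \|\tilde v_k-v_k\|_{C^j}\leq C_jr_k^{P_k-2A^2j},\qquad \|v_{k+1}-\tilde v_k\|_{C^j}\leq C_jr_{k+1}^{-2j}\big(1+\|\tilde v_k\|_{C^j}\big)^j.
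\end{align}
Put $x_k=\log(2+\|v_k\|_{C^j})/\log(1/r_k)$, and recall that $r_{k+1}\leq r_k^{P_k}$. Once $P_k\geq5A^2j$ and $r_k$ is small in terms of $j$, \eqref{eq:Cj} implies $x_{k+1}\leq3j+x_k/4$. Hence $x_k$ is bounded. Interpolating between this bound and Proposition~\ref{prop:pair}(3), we get
\begin{align*}
 \|v_{k+1}-\tilde v_k\|_{C^i}\leq C_j\,r_{k+1}^{(P_k-\sup_nx_n)/2},\qquad j=2i.
\end{align*}
Since $P_k\to\infty$, the sequence $v_k$ converges in every $C^i$. For $j=2p$, our hypotheses give $x_k\leq8p$ for all $k\geq0$. The same estimates then yield $\|V-v_0\|_{C^p}\leq\rho_0$.

\emph{The set $\cK$.}
Let $\cK_j$ be the closed $\sqrt{a_j}$-neighborhood of the active energies of stage $j$. These sets decrease, and we put $\cK=\bigcap\cK_j$. The set $\cK_j$ is covered by at most $1/r_j$ intervals of length at most $2r_j^{P_j/2}$. Hence $\cK$ has Hausdorff dimension zero.

\emph{Continuous spectrum.}
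Let $\Pi_k(x)$ be the orthogonal projection onto the span of all states of stage $k$ along the orbit of $x$. These states are orthonormal. The vector $\Pi_k(x)e_0=\sum_m\phi_m(0)\phi_m$ involves at most $\ell_k$ states, all from one box, and their energies $E_m$ are $g_k$-separated. By \eqref{eq:mix} and induction, $\|\phi_m\|_\infty\leq(9/10)^k$. By (T2) and \eqref{eq:limit}, $\|(H_V(x)-E_m)\phi_m\|\leq5a_k$.

Let $\Psi$ be a normalized eigenfunction of $H_V(x)$. Its eigenvalue is within $g_k/2$ of at most one $E_m$. Therefore
\begin{align*}
 |\langle\Psi,\Pi_k(x)e_0\rangle|\leq(9/10)^k+10\,\ell_ka_k/g_k\to0.
\end{align*}
Also, for fixed $j$ and $k\geq j$,
\begin{align*}
 \|\mathbf 1_{\R\setminus\cK_j}(H_V(x))\Pi_k(x)e_0\|\leq10\,\ell_ka_k/\sqrt{a_j}\to0.
\end{align*}
Let $Q_j(x)$ be the projection onto the continuous spectral subspace of $H_V(x)$ in $\cK_j$. The two limits show that $\langle e_0,(1-Q_j(x))\Pi_k(x)e_0\rangle\to0$ for every $x$.

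The functional $\mathcal T(B)=\int\langle e_0,B(x)e_0\rangle\,dx$ is a positive trace on covariant families, and $\mathcal T(\Pi_k)=\mes\cA_k$. By dominated convergence,
\begin{align*}
 \mathcal T(Q_j)\geq\limsup_k\mathcal T(Q_j\Pi_k)=\lim_k\mes\cA_k\geq\mes\cA_0-2r_0^2.
\end{align*}
Now let $j\to\infty$. Since $\cK$ has Lebesgue measure zero, the continuous spectrum in $\cK$ is singular.
\end{proof}

\subsection{A local maximum as the initial tower}
\

The following statement is contained in \cite[Proposition~6.3]{HSY}. It appears there within a proof by contradiction. As noted at the end of \cite[Section~4.1]{HSY}, the construction applies to every generalized eigenvalue $E_1$ in a subset of $\operatorname{int}\mathcal J$ of full DOS measure. Such energies exist whenever $\operatorname{int}\mathcal J$ meets the spectrum.

\begin{proposition}[Han--Schlag--Yang]\label{prop:HSY}
Let $V_0$ and $\mathcal J$ be as in Theorem~\ref{thm:smooth}. There are $E_1\in\operatorname{int}\mathcal J$ and $c_0,C_0>0$ with the following property. For every sufficiently large integer $D$, there are arbitrarily large $q$, an interval $\Lambda$ of length $Q\in[Dq,2Dq]$, and a Rellich function of $H_\Lambda$ with a local maximum $E_*$ at a phase $x_*$, such that:
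\begin{enumerate}
\item $E_*\to E_1$ as $q\to\infty$;
\item $E_*$ has distance at least $e^{-C_0q}$ from the other eigenvalues of $H_\Lambda(x_*)$;
\item its normalized eigenvector $\phi$ satisfies $|\phi(\min\Lambda)|+|\phi(\max\Lambda)|\leq2e^{-c_0Q}$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Let $A=100\tau^3$, $P=A^3$, $p=2$, and $4c_*=\min_{\mathcal J}L_{V_0}$. Choose $K\geq4$ with $K(2-\alpha)>3$, and then $D$ with $c_0D\geq2(K+1)P^3(C_0+1)$. Apply Proposition~\ref{prop:HSY} with large $q$, translate $\Lambda$ to $[0,Q)$, and put
\begin{align*}
 g=e^{-(C_0+1)q},\qquad r=g^K,\qquad \rho=r^{1/A}.
\end{align*}
Choose $m$ with $\phi(m)^2\geq1/Q$. By Lemma~\ref{lem:delete} and a Neumann series,
\begin{align*}
 \|(H_{\Lambda\setminus\{m\}}(x)-E_*)^{-1}\|\leq1/g\qquad\text{for complex }x\text{ with }|x-x_*|\leq cg.
\end{align*}
Let $f(x)$ and $\psi(x)$ be the quantities $F_{mm}$ and $\psi_m$ of Section~\ref{sec:schur} for $H_\Lambda(x)$ and $S=\{m\}$ at energy $E_*$. Then $f$ is holomorphic and $O(1/g)$ on this disk, and $f(x_*)=0$. By \eqref{eq:FH} and the Feynman--Hellmann formula, $f'(x_*)$ is a multiple of the slope of the Rellich function at $x_*$. Hence $f'(x_*)=0$.

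Let $X$ be the interval of length $r$ centered at $x_*$. Let $\chi$ be a smooth cutoff at scale $r$, equal to $1$ on $X$ and supported in the doubled interval. Define $v_0$ by
\begin{align*}
 v_0(x+m\omega)=V_0(x+m\omega)-\chi(x)f(x).
\end{align*}
The Cauchy estimates give $\|v_0-V_0\|_{C^j}\leq C_jr^{2-j}g^{-3}$ for all $j\geq0$. Consequently, for large $q$,
\begin{align*}
 \|v_0-V_0\|_\infty\leq r,\qquad \|v_0-V_0\|_{C^\alpha}\leq Cr^{2-\alpha}g^{-3}\to0,\qquad 2+\|v_0\|_{C^4}\leq r^{-16}.
\end{align*}

By \eqref{eq:DC}, the first $Q$ translates of the doubled interval are disjoint. So for $x\in X$, the potential on $\Lambda$ has changed only at the site $m$, and $E_*$ has become an exact eigenvalue with eigenvector $\psi(x)$. By \eqref{eq:cramer}, the boundary values of $\psi(x)$ are at most $(1-Cr/g)^{-Q}\leq2$ times those of $\psi(x_*)=\phi/\phi(m)$. Their sum is therefore at most
\begin{align*}
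 4\sqrt Q\,e^{-c_0Q}\leq(rg)^{P^3},
\end{align*}
by the choice of $D$. Since $\|\psi(x)\|\geq1$, the single cell $X$ with the active site $m$ is a flat tower with constant $1$. Its active set has measure $r$.

For large $q$, the bounds \eqref{eq:A1} and $Q\leq1/\rho$ are clear. The exponent $L_{V_0}$ is continuous by~\cite{BJ}, and $\log(1/\eta)$ is a fixed multiple of $\log(1/\rho)$. By \eqref{eq:minmax} and \eqref{eq:dini}, as $q\to\infty$, condition \eqref{eq:A2} holds with $\gamma\to0$, and $L_{v_0}(E+i\rho^2)\to L_{V_0}(E)$ uniformly in $E$. Proposition~\ref{prop:iter} now gives $V$ and $\cK\subset\mathcal J$ satisfying \eqref{eq:close} and $\nu_V^{\rm sc}(\cK)\geq r-2r^2>0$.
\end{proof}

\subsection{Large coupling}
\

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Let $h=1/\lambda$, $c_*=1$, and $A=100\tau^3$. Fix $P\geq\max\{A^3,10A^2p\}$ with $10P^{-2}\leq\min\{\delta,\frac12\}$. Put $g=1$, and define $r=\rho^A$ by $r^{P^3}=2h$. Then \eqref{eq:A1} holds for small $h$, and \eqref{eq:A2} holds trivially with
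\begin{align*}
 \gamma=\log(1/\eta)\leq4P^{-2}\log\lambda.
\end{align*}
Moreover, for all real $E$,
\begin{align*}
 L_{v_0}(E+i\rho^2)\geq\log(\rho^2/h)\geq(1-P^{-2})\log\lambda.
\end{align*}

Take as cells a maximal packing of the interior of $\{v_0'=0\}$ by disjoint intervals of length $r$. Give them height $1$, active site $0$, and the value of $v_0$ as energy. The state $e_0$ has residual $\sqrt2h\leq\varepsilon$, so this is a flat tower with constant $1$. Its measure tends to $\mathfrak m$ as $\lambda\to\infty$.

For large $\lambda$, Proposition~\ref{prop:iter} yields a potential $v$ with $\|v-v_0\|_{C^p}<\delta$ and a set $\cK$ with $\nu_v^{\rm sc}(\cK)\geq\mathfrak m-\delta$. By \eqref{eq:limit}, $L_v\geq(1-10P^{-2})\log\lambda$. Multiplying the operator and $\cK$ by $\lambda$ completes the proof.
\end{proof}

\end{document}
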